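\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,slashed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\calclayout

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fh}{\widehat{\mathcal{F}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\D}{\slashed{D}}
\newcommand{\fD}{\mathfrak{D}}
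\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\SW}{\textnormal{SW}}
\newcommand{\Spin}{\textnormal{Spin}}
\newcommand{\End}{\textnormal{End}}
\newcommand{\Pic}{\textnormal{Pic}}
\newcommand{\sign}{\textnormal{sign}}

\title{Prescribing the count of multi-monopoles on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The signed count of solutions to the Seiberg--Witten equations with $N$ spinors on a 3-manifold depends on a chamber in the space of metrics and auxiliary connections. We show that this dependence can be arbitrary. On every closed oriented 3-manifold with $b_1>0$, and for every even $N\geq 8$, each finitely supported integer-valued function on the set of spin$^c$ structures is the count in some chamber. For every $N\geq 2$, the count in a given spin$^c$ structure takes every integer value, provided that for $N=2$ the auxiliary bundle has the matching determinant. The proof passes to a mapping torus which is a branched double cover of the 3-manifold. In an adiabatic limit, the walls correspond to intersections of two Legendrian submanifolds in a space of nilpotent Higgs fields, and we move these Legendrians to produce the required jumps.
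\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This article studies which numbers occur as counts of multi-monopoles on a closed 3-manifold. We first recall what is known about these counts, and then state our results and describe their proof.

\subsection{Background}

The multi-monopole equations on a closed oriented 3-manifold $Y$ are the Seiberg--Witten equations for a spinor twisted by a Hermitian bundle $E$ of rank $N$. They depend on a spin$^c$ structure $\s$, a metric $h$, a unitary connection $B$ on $E$, and a closed 2-form $\eta$. For $N\geq 2$ there is no a priori bound on the spinor. Haydys and Walpuski showed that an unbounded sequence of solutions subconverges, after rescaling, to a \emph{Fueter section}, which may be singular along a closed subset of $Y$ \cite{HW}. When $N=2$ these limits are $\Z_2$-harmonic spinors. If $(h,B)$ admits no Fueter section and $b_1(Y)>0$, Doan defined a signed count $\SW_Y(\s,h,B)\in\Z$ \cite{Doan}. It is locally constant in $(h,B)$, so it depends only on a \emph{chamber}. Its jumps between chambers are expected to cancel those in the count of $G_2$ instantons \cite{DS,HW}.

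Little is known about the values of this count. Doan and Thakar computed it on $S^1\times\Sigma$ in the chamber of product parameters \cite{Doan,Thakar}. Doan and Walpuski described the moduli space near a nowhere vanishing Fueter section \cite{DW1}, and for $N=2$ they proved a wall-crossing formula along paths which meet no singular Fueter section \cite{DW2}. That hypothesis is hard to verify, as it is not even known that generic parameters have no singular Fueter sections. Wilson constructed multi-monopoles on mapping tori from the fixed points of a monodromy map \cite{W1}. For torus bundles he obtained lower bounds in many chambers, and predicted that on spin$^c$ structures of fibre degree zero the count can be any non-negative function of total sum at most $N$. In \cite{W2} he computed fixed point counts for $S^1\times\Sigma$ and $N=2$, which are conjectured there to equal the counts of multi-monopoles.

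\subsection{Prescribing the count}

Throughout, $Y$ is a closed, connected, oriented 3-manifold with $b_1(Y)>0$. We fix a cohomology class for $\eta$ such that no spin$^c$ structure has a reducible solution. The count is independent of this class when $b_1(Y)>1$. For parameters without Fueter sections, the function $\s\mapsto\SW_Y(\s,h,B)$ has finite support (Lemma \ref{compactness}). Our main theorem says that there is no other constraint.

\begin{theorem}\label{main}
Let $E\to Y$ be a Hermitian bundle of even rank $N\geq 8$, and let $n:\Spin^c(Y)\to\Z$ be any function with finite support. Then there are a metric $h$ and a unitary connection $B$ on $E$, admitting no Fueter sections, such that
$$\SW_Y(\s,h,B)=n(\s)\quad\text{for every }\s\in\Spin^c(Y).$$
\end{theorem}

In these ranks the counting function therefore retains no information about $Y$. For example, every $Y$ has a chamber in which all counts vanish, whatever its Seiberg--Witten invariants are. For a single spin$^c$ structure we can treat every rank.

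\begin{theorem}\label{single}
Let $E\to Y$ be a Hermitian bundle of rank $N\geq2$ and let $\s\in\Spin^c(Y)$. If $N=2$, assume that $c_1(E)=-c_1(\s)$. Then there are parameters $(h_k,B_k)$ for $k\in\Z$, admitting no Fueter sections, such that
$$\SW_Y(\s,h_k,B_k)=k,$$
while $\SW_Y(\s',h_k,B_k)$ is independent of $k$ for every $\s'\neq\s$.
\end{theorem}

The hypothesis for $N=2$ holds when $E$ is trivial and $\s$ comes from a spin structure. So on every $Y$ and in every rank $N\geq 2$ there are infinitely many chambers with different counts, and open sets of parameters with arbitrarily many multi-monopoles.

\begin{remark}
Theorem \ref{main} is false for $N=2$ and $b_1>1$, since charge conjugation relates the counts for $\s$ and $\bar\s\otimes(\det E)^{-1}$. We do not know whether it holds for odd $N$ or for $N=4,6$. Nor do we address the conjecture that Fueter sections occur only in codimension one. Our method is to build special paths of parameters along which \emph{all} Fueter sections can be found.
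\end{remark}

\subsection{Walls and Legendrian chords}

The proof has three parts. The first is a change of manifold. By a construction of Sakuma \cite{Sakuma}, a Heegaard splitting of $Y$ with surface $\Sigma$ presents $Y$ as the quotient of a mapping torus $X$ with fibre $\Sigma$ by an involution. Proposition \ref{smoothing} shows that the count of invariant multi-monopoles on $X$ is a count on $Y$.

The second part is an adiabatic limit, in the spirit of \cite{DoSa,Salamon,W1}. Fueter sections on a Riemann surface are nilpotent Higgs fields of rank one \cite{Doan,W2}. Wilson works with paths of bundles that have no such Higgs fields. We instead use paths along which they persist. The normalised Higgs fields then form a contact manifold, and the two handlebodies determine two Legendrian submanifolds of it. Theorem \ref{adiabatic} shows that the Fueter sections on a long mapping torus are all non-singular, and that they correspond to intersections of these Legendrians. Each relevant crossing changes one count by $\pm1$.

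The third part is to move the Legendrians. For Theorem \ref{single} the contact manifold is a circle, which we rotate. Successive crossings have the same sign when the Heegaard genus is even. For Theorem \ref{main} it is a circle bundle over a complex surface whose fundamental group surjects onto $H^2(Y,\Z)$. We show that every Hamiltonian flow on this surface can be approximated by changing $B$. Finger moves then alter the count in one spin$^c$ structure at a time.

\section{The multi-monopole equations on 3-manifolds}\label{general}

This section fixes conventions and proves the wall-crossing formula that we need. We work with Fueter sections of class $W^{1,2}$, so no assumption on their singular sets is ever made.

\subsection{The count of multi-monopoles}

Let $W=\R\oplus T^*Y$ be the bundle of quaternion algebras determined by the metric and orientation. A \emph{Clifford module} is a Hermitian bundle $V$ of rank $2N$ with a left action $\gamma$ of $W$ in which unit covectors act unitarily. A \emph{connection} $B$ on $V$ is required to be unitary and to make $\gamma$ parallel. Fix a spin$^c$ structure $\s_0$ with spinor bundle $S$ and a spin$^c$ connection. Then $V=S\otimes E$, and $B$ is the same thing as a unitary connection on $E$. For a Hermitian line bundle $L$, the multi-monopole equations for $\s_0\otimes L$ are
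\begin{equation}\label{SW}
\D_{AB}\Psi=0,\qquad \star(F_A+\eta)=\mu(\Psi).
\end{equation}
Here $A$ is a unitary connection on $L$, $\Psi\in\Gamma(V\otimes L)$, and $\langle\mu(\Psi),a\rangle=\frac12\langle\gamma(a)\Psi,\Psi\rangle$ for imaginary 1-forms $a$. All inner products are real, and $\|\cdot\|$ is the $L^2$ norm. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\|\D_{AB}\Psi\|^2=\int|\nabla_{AB}\Psi|^2+\langle\RR\Psi,\Psi\rangle+2\langle\star F_A,\mu(\Psi)\rangle,
\end{equation}
where $\RR$ depends only on the curvature of $(h,B)$.

Let $\fd$ be the Dirac operator of $W$, whose kernel is $H^0\oplus H^1$. The gauge-fixed linearisation of \eqref{SW} is the self-adjoint operator
$$\DD_{A,\Psi}=\begin{pmatrix}\fd&-\fa_\Psi^*\\-\fa_\Psi&-\D_{AB}\end{pmatrix}\quad\text{on }\Gamma(iW)\oplus\Gamma(V\otimes L),\qquad \fa_\Psi q=\gamma(q)\Psi .$$
For generic $(B,\eta)$ it is invertible at every irreducible solution. The sign of such a solution is the parity of the spectral flow from $\DD_{A,0}+\kappa$ to $\DD_{A,\Psi}+\kappa$, for small $\kappa>0$. A set of solutions on which $\|\Psi\|$ is bounded is precompact modulo gauge. The signed count $\SW(L,h,B)$ is constant along paths of parameters on which $\|\Psi\|$ is bounded and there are no reducibles. For these facts see \cite[Section 2]{Doan} and \cite[Section 2]{DW2}.

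We also need this theory on a 3-manifold $X$ with an orientation-preserving isometric involution $\iota$, lifted to an involution of $V$, whose fixed set is a link $Z$. In that setting \emph{all sections, connections and gauge transformations are understood to be invariant}, and $L$ is pulled back from $X/\iota$. We write $\SW_X$ for the resulting count. Everything in this section applies to it with the same proofs, and transversality is achieved by perturbations supported away from $Z$.

\subsection{Fueter sections and compactness}

Give the Hermitian endomorphisms of $V$ the inner product $\frac12(\operatorname{tr}ww'+\operatorname{tr}w\operatorname{tr}w')$. The map
$$\Psi\mapsto w=\Psi\Psi^*/|\Psi|$$
is then an isometric embedding of $V/U(1)$ as a bundle of closed cones $\mathcal{C}$. Thus $\Psi\in\Gamma(V\otimes L)$ determines a section $w$ of $\mathcal C$ with $|w|=|\Psi|$ and $|\nabla w|\leq|\nabla_{AB}\Psi|$. Equality holds exactly where $\nabla_{AB}\Psi\perp i\Psi$. The quantities $\mu(\Psi)$ and $\langle\RR\Psi,\Psi\rangle$ are quadratic polynomials in $w$. Put
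$$Q(w)=\int|\nabla w|^2+\langle\RR\Psi,\Psi\rangle,\qquad \X=\{w\in\mathcal{C}:\mu(w)=0\}.$$
The fibres of $\X\setminus0$ are smooth. Their tangent space at $w$ is the Clifford submodule $H=(\operatorname{im}\fa_\Psi)^\perp\subset V$. So we can define $\fD w=\sum_j\gamma(e^j)\nabla_jw$ where $w\neq0$, and we set $\fD w=0$ where $w=0$.

\begin{defn}
A \emph{Fueter section} is a $W^{1,2}$ section $w\not\equiv0$ of $\X$ with $\fD w=0$ almost everywhere.
\end{defn}

This includes the singular Fueter sections of \cite{HW,Doan}. A smooth nowhere vanishing section $w$ of $\mathcal C$ determines a line bundle $L_w$, a lift $\Psi\in\Gamma(V\otimes L_w)$, and a unique connection $A_w$ with $\nabla_{A_wB}\Psi\perp i\Psi$. If $\mu(w)=0$, then $\D_{AB}\Psi=0$ holds if and only if $A=A_w$ and $\fD w=0$. This is the Haydys correspondence \cite{Haydys}.

On the total space of $\X\setminus 0$ consider the 2-form $\Xi=\sum_je^j\wedge\langle\gamma(e^j)\Psi,\nabla\Psi\rangle$. Since $\mu=0$, the pointwise form of \eqref{weitz} is
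\begin{equation}\label{energy}
d(w^*\Xi)=w^*d\Xi=\big(|\nabla w|^2+\langle\RR\Psi,\Psi\rangle-|\fD w|^2\big)\,\mathrm{vol}.
\end{equation}
This holds distributionally for every $W^{1,2}$ section of $\X$. To see this, extend $\Xi$ homogeneously to all non-zero Hermitian endomorphisms and multiply it by a cut-off function of $|w|/\delta$ vanishing near $0$. The resulting form has at most one vertical leg, so $d$ commutes with its pullback by smooth approximation. The error from the cut-off is bounded by the integral of $C(|\nabla w|^2+|w|^2)$ over $\{0<|w|<\delta\}$, which tends to zero with $\delta$. In particular,
\begin{equation}\label{Q}
Q(w)=\|\fD w\|^2\quad\text{for all }w\in W^{1,2}(\X).
\end{equation}
This gives a short proof of the following weak form of the theorem of \cite{HW}.

\begin{lemma}\label{compactness}
Let $(A_n,\Psi_n)$ solve \eqref{SW} for arbitrary line bundles and a convergent sequence of parameters. If $R_n=\|\Psi_n\|\to\infty$, then the sections $w_n$ determined by $\Psi_n/R_n$ subconverge in $L^2$ to a Fueter section. The parameters without Fueter sections form an open set. On it the count is defined, is locally constant, and vanishes for all but finitely many $L$.
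\end{lemma}

\begin{proof}
For a solution with $\|\Psi\|=R$, let $w$ be determined by $\Psi/R$. Then \eqref{weitz} gives
\begin{equation}\label{basic}
Q(w)+2R^2\|\mu(w)\|^2\leq2\int\langle\star\eta,\mu(w)\rangle .
\end{equation}
Hence $w_n$ is bounded in $W^{1,2}$, $\mu(w_n)\to0$, and $\limsup Q(w_n)\leq0$. A weak limit is a section of $\X$ of norm one with $Q\leq0$, so it is a Fueter section by \eqref{Q}. The same argument applies to a sequence of normalised Fueter sections, which proves openness. Finally, if $R$ is bounded then \eqref{basic} bounds $\|F_A\|$, and this leaves finitely many possibilities for $L$.
\end{proof}

\subsection{A wall-crossing formula}

Let $\Psi$ be nowhere zero with $\mu(\Psi)=0$, and let $A$ be any connection. Define the self-adjoint elliptic operator $\FF=-\pi_H\D_{AB}$ on $\Gamma(H)$. At a Fueter section, $-\FF$ is the linearisation of $\fD$. The next lemma is a standard concentration estimate, of a kind also used in \cite{DW1}.

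\begin{lemma}\label{concentration}
Let $P$ be a smooth self-adjoint endomorphism of $iW$. As $R\to\infty$, the resolvent $(\DD_{A,R\Psi}+P+i)^{-1}$ converges in norm to $(\FF+i)^{-1}\pi_H$. The convergence is uniform in compact families.
\end{lemma}

\begin{proof}
Write $\xi^\perp$ for the component of $\xi$ in $iW\oplus H^\perp$. The operator $\D_{AB}\fa_\Psi-\fa_\Psi\fd$ has order zero, so the terms of $\|\DD_{A,R\Psi}\xi\|^2$ which are linear in $R$ are bounded by $CR\|\xi^\perp\|\|\xi\|$. Therefore
$$\|\nabla\xi\|^2+R^2\|\xi^\perp\|^2\leq C\|(\DD_{A,R\Psi}+P+i)\xi\|^2 .$$
Suppose that $R_n\to\infty$ and $(\DD_{A,R_n\Psi}+P+i)\xi_n\rightharpoonup f$. Then $\xi_n$ subconverges strongly in $L^2$ to a $W^{1,2}$ section $\xi$ of $H$. Testing against sections of $H$ gives $(\FF+i)\xi=\pi_Hf$. This implies convergence in norm.
\end{proof}

\begin{defn}\label{crossing}
Let $B_\lambda$ be a path of connections. A Fueter section $w$ for $B_{\lambda_0}$ is a \emph{transverse crossing} if it is smooth and nowhere zero, $\ker\FF=\R\Psi$, and
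$$c(w):=\int\langle\gamma(\del_\lambda B)\Psi,\Psi\rangle\neq0.$$
Let $\nu(w)=\pm1$ be the parity of the spectral flow from $\DD_{A_w,0}+\kappa$ to $\DD_{A_w,R\Psi}+\kappa$, where $\kappa>0$ is small and then $R$ is large. Put $\sign(w)=\nu(w)\,\sign\,c(w)$.
\end{defn}

By Lemma \ref{concentration} this sign is well defined, and it is constant in continuous families of transverse crossings. For $N=2$ on a manifold, the following formula is due to Doan and Walpuski \cite{DW2}; see also \cite{DW1}. We give a variational proof which covers all $N$ and the invariant setting.

\begin{prop}\label{wallcrossing}
Let $B_\lambda$, $\lambda\in[0,1]$, be a path of connections. Suppose that there are finitely many Fueter sections of norm one along the path, and that all of them are transverse crossings with $0<\lambda<1$. Then, up to a universal sign,
$$\SW(L,h,B_1)-\SW(L,h,B_0)=\sum_{L_w\simeq L}\sign(w).$$
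\end{prop}

\begin{proof}
Take $R$ large. After a generic perturbation, the triples $(\lambda,A,\Psi)$ solving \eqref{SW} with $\|\Psi\|\leq R$ form a compact oriented 1-manifold. So the left hand side is the signed count of triples with $\|\Psi\|=R$. This is a problem of index zero without reducibles. By Lemma \ref{compactness}, each of its solutions has $(\lambda,w)$ close in $\R\times L^2$ to one of the crossings, uniformly for $\eta$ in a compact family. The count is thus a sum of contributions from the crossings. Each contribution is unchanged when $\eta$ moves along a path of closed forms fixed in advance.

For the crossing $(\lambda_0,w_0)$, with lift $(A_0,\Psi_0)$, we choose $\eta=-F_{A_0}$. We claim that for large $R$ the only nearby solution, for any $L$, is $(\lambda_0,A_0,R\Psi_0)$. For sections of $\mathcal C$ define
$$\mathcal{Q}(\lambda,w)=Q_\lambda(w)+2\int\langle\star F_{A_0},\mu(w)\rangle .$$
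By \eqref{basic}, solutions satisfy $\mathcal Q+2R^2\|\mu\|^2\leq0$. For smooth nowhere vanishing $w$, equation \eqref{weitz} gives
$$\mathcal Q=\|\D_{A_wB_\lambda}\Psi\|^2-2\int\langle\star(F_{A_w}-F_{A_0}),\mu(w)\rangle .$$
So $(\lambda_0,w_0)$ is a critical point of $\mathcal Q$ with value zero. On vectors $(\dot\lambda,\psi)$ tangent to $\X$, the quadratic term of $\mathcal Q$ is
\begin{equation}\label{hessian}
\|\FF\psi-\dot\lambda\,\pi_H\gamma(\del_\lambda B)\Psi_0\|^2 .
\end{equation}

Write $v=w-w_0$. After integrating by parts, $\mathcal Q=\|\nabla v\|^2+\int G(\lambda,v)$, where $G$ is a pointwise quadratic polynomial in $v$ with smooth coefficients. By criticality, its linear coefficient at $\lambda_0$ is normal to $\mathcal C$. Whenever $w_0+v\in\mathcal C$, the normal component of $v$ is at most $C|v|^2$. Setting $d=\|v\|+|\lambda-\lambda_0|$, we conclude that solutions satisfy
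$$\|\nabla v\|^2+R^2\|\mu(w)\|^2\leq Cd^2 .$$
Suppose there are solutions with $R_n\to\infty$ and $0<d_n\to0$. Then $(\lambda_n-\lambda_0,v_n)/d_n$ subconverges to some $(\dot\lambda,\psi)\neq0$, weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere. The limit $\psi$ is tangent to $\X$, since $\mu(w_n)/d_n\to0$. It is orthogonal to $\Psi_0$, since $\|w_n\|=1$. Divide $\mathcal Q\leq0$ by $d_n^2$, and use lower semicontinuity for $\|\nabla v\|^2$ and dominated convergence for $G$. This shows that \eqref{hessian} vanishes, which contradicts transversality. So $(\lambda,w)=(\lambda_0,w_0)$, and the Haydys correspondence proves the claim.

By Lemma \ref{concentration}, $\ker\DD_{A_0,R\Psi_0}$ is spanned by $(0,\Psi_0)$. The linearisation of our index zero problem is this operator, bordered by the column $-\gamma(\del_\lambda B)R\Psi_0$ and the row $\langle\Psi_0,\cdot\rangle$. It is invertible because $c(w_0)\neq0$, and its sign is $\nu(w_0)\,\sign\,c(w_0)$ up to a universal factor.
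\end{proof}

\section{Mapping tori as branched covers}\label{covers}

We now present $Y$ as the quotient of a mapping torus, and show that multi-monopoles may be counted upstairs.

\subsection{The double cover of a Heegaard splitting}

Choose a Heegaard splitting of $Y$ whose surface $\Sigma$ has \emph{even} genus $g\geq4$. A handlebody is the mapping cylinder of $\Sigma\to\Sigma/\sigma$ for a reflection $\sigma$ with planar quotient. So there are reflections $\sigma_0,\sigma_1$ such that $Y$ is obtained from $[0,1]\times\Sigma$ by identifying $(j,z)\sim(j,\sigma_jz)$ for $j=0,1$. Following Sakuma \cite{Sakuma}, define
$$\iota_j(\tau,z)=(2j-\tau,\sigma_jz),\qquad X=(\R\times\Sigma)/\langle\iota_1\iota_0\rangle .$$
This is a mapping torus. The maps $\iota_j$ induce one involution $\iota$ of $X$, and $X/\iota=Y$.

Choose metrics $h_\tau$ on $\Sigma$ for $\tau\in[0,1]$, all with the same area form. We require $h_\tau$ to be constant on $J=[\frac13,\frac23]$. Near $\tau=j$ it should be constant, $\sigma_j$-invariant, and a flat cylinder around each fixed circle. By Moser's theorem this is possible after an isotopy of $\sigma_1$. For $\e>0$ put
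$$h_\e=dt^2+h_\tau,\qquad t=\tau/\e,$$
and extend this to $X$ by reflection. Near each component of the fixed link $Z$, the manifold $X$ is a flat product $S^1\times D^2$ on which $\iota$ rotates the disc by $\pi$. We choose the representative $\eta$ of our cohomology class to vanish near $Z$.

\subsection{Smoothing the quotient}

Fix $\e$ and write $h=h_\e$. Near $Z$, the quotient metric on $Y$ is $d\theta^2+4dr^2+r^2d\varphi^2$. Define the smooth metric $h^\delta$ by replacing $4dr^2$ with $k(r/\delta)^2dr^2$, where $k$ increases from $1$ near $0$ to $2$ on $[1,\infty)$. The normal discs then have non-negative Gauss curvature, and the metrics $h^\delta$ are uniformly equivalent.

Near a component of $Z$, an equivariant Clifford module $V$ is a sum of copies of the two Dolbeault modules $\underline{\CC}\oplus\Lambda^{0,1}$ and $\underline{\CC}\oplus\Lambda^{1,0}$ of the normal disc. Using instead the corresponding modules of the smoothed disc, we get a Clifford module $V^\delta$ on $Y$, which we call the \emph{smoothing} of $V$. The smoothing of $W\otimes\CC$ is $W\otimes\CC$. Every Clifford module on $Y$ is a smoothing, because complex bundles on a solid torus are trivial.

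A connection $B$ on $V$ is, near $Z$, the Levi-Civita connection of these models plus a bounded 1-form $b$. Let $B^\delta$ be the Levi-Civita connection of the smoothed models plus $\chi b$, where $\chi$ rises from $0$ to $1$ on $\delta\leq r\leq2\delta$.

\begin{prop}\label{smoothing}
Suppose that $(h,B)$ has no Fueter sections on $X$. Then for small $\delta>0$ the pair $(h^\delta,B^\delta)$ has no Fueter sections on $Y$, and $\SW_Y(L,h^\delta,B^\delta)=\SW_X(L,h,B)$ for all $L$.
\end{prop}

\begin{proof}
On the Dolbeault models, the Weitzenb\"ock curvature is zero on functions and is the Gauss curvature on 1-forms. So $\RR^\delta=\RR$ outside a tube of volume $O(\delta^2)$, and $\RR^\delta\geq-C/\delta$ inside it. This negative part has $L^{3/2}$ norm $O(\delta^{1/3})$, so it is absorbed using the Kato and Sobolev inequalities. The proof of Lemma \ref{compactness} therefore applies to sequences with $\delta_n\to0$. Indeed, such sequences are bounded in $L^6$, so no mass is lost at $Z$, and a limit of finite energy extends across $Z$ in $W^{1,2}$. We conclude that for small $\delta$ there are no Fueter sections, and that solutions have uniformly bounded $\|\Psi\|_{L^6}$, $\|\nabla_{AB}\Psi\|$ and $\|F_A\|$. This remains true for small perturbations of $(B,\eta)$ away from $Z$. So it suffices to treat one $L$, and we may assume that its moduli space on $X$ is regular.

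Fix a connection on $L$ which is trivial near $Z$, and let $\DD^\delta=\fd^\delta\oplus(-\D^\delta)$ be the resulting operator. Identify the bundles for different $\delta$, using any measurable isometry inside the tube. The curvature bound gives
$$\|\xi\|_{L^6}+\|\nabla\xi\|\leq C\|(\DD^\delta+i)\xi\|.$$
If $(\DD^{\delta_n}+i)\xi_n\rightharpoonup f$, it follows that $\xi_n$ subconverges in $L^5$ to an invariant $W^{1,2}$ section on $X$ solving $(\DD^0+i)\xi=f$. Thus
\begin{equation}\label{resolvent}
(\DD^\delta+i)^{-1}\to(\DD^0+i)^{-1}\quad\text{in norm, as maps }L^2\to L^5 .
\end{equation}
The same holds with $i$ replaced by a small real $\kappa>0$. As $\dim\ker\fd^\delta=1+b_1(Y)$ for all $\delta\geq0$, the non-zero eigenvalues of $\fd^\delta$ stay away from zero. Hence, in Coulomb gauge with bounded harmonic part, any sequence of solutions with $\delta_n\to0$ subconverges in $L^5$ to a solution $(a_*,\Psi_*)$ on $X$.

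Near this solution use the gauge condition $d^*a+i\operatorname{Im}(\Psi_*,\Psi)=0$ that appears in $\DD$. It can be imposed by a small gauge transformation, because $\Delta+|\Psi_*|^2$ is uniformly invertible. With the usual auxiliary function, the gauge-fixed equation has the form $\DD^\delta\xi+P^\delta(\xi)=0$. Here $P^\delta$ is a pointwise quadratic polynomial with bounded coefficients, which depend on $\delta$ only inside the tube. By \eqref{resolvent} and H\"older's inequality, the maps
$$\xi\mapsto\xi+(\DD^\delta+\kappa)^{-1}(P^\delta(\xi)-\kappa\xi)$$
converge in $C^1$ on bounded subsets of $L^5$. By the implicit function theorem there is exactly one solution near $(a_*,\Psi_*)$, and it is regular. The paths of operators which define its sign converge in the norm resolvent sense, so the signs agree.
\end{proof}

\section{Fueter sections in the adiabatic limit}\label{limit}

From now on we work on $X$. In this section we find all Fueter sections for small $\e$, under a hypothesis on the restriction of $B$ to the fibres.

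\subsection{Nilpotent Higgs fields and chords}

We use one Clifford module $V$ for all $\e$, by identifying the unit covectors $dt$. Let $I=\gamma(dt)$, with eigenbundles $V^\pm$. A connection $B$ amounts to a covariant derivative $\nabla_\tau$ together with a holomorphic structure $\E_\tau$ on $V^+$ over each fibre $\Sigma_\tau$. We have $V^-=V^+\otimes\Lambda^{0,1}$. Since the area form is constant,
$$\D_B=\e I\nabla_\tau+D_\tau,\qquad D_\tau=\sqrt2(\delbar_{\E_\tau}+\delbar_{\E_\tau}^*),$$
as in \cite{Salamon} and \cite[Section 3]{W1}. Correspondingly $\fD=I\nabla_t+\fD_\tau$.

Write $\Psi=(\alpha,\beta^*)$ with $\alpha\in\E$ and $\beta\in\E^*\otimes K$. Then $\mu(\Psi)=0$ means that $|\alpha|=|\beta|$ and $\beta\alpha=0$. So $\phi=\alpha\otimes\beta$ identifies $\X$ with the nilpotent elements of rank at most one in $\End\,\E\otimes K$. We have $|\delbar\phi|\leq C|w||\fD_\tau w|$, and $\fD_\tau w=0$ is equivalent to $\delbar\phi=0$. Let $\Fh(\E)$ be the set of such holomorphic $\phi\not\equiv0$, and let $\F(\E)=\Fh(\E)/\CC^*$, which is compact.

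\begin{defn}
A holomorphic bundle $\E$ is \emph{clean} if every $\phi\in\Fh(\E)$ is nowhere zero, and $\Fh(\E)$ is a manifold whose tangent spaces are the kernels of the linearised equation. A connection $B$ is \emph{regular} if every $\E_\tau$ is clean and the spaces $\Fh_\tau=\Fh(\E_\tau)$ form a smooth fibre bundle. For a family of regular connections we require a smooth fibre bundle over all the parameters.
\end{defn}

Let $B$ be regular, and view points $x\in\Fh_\tau$ as sections of $\X$ over $\Sigma_\tau$. Call a path $x(\tau)$ \emph{parallel} if $\nabla_\tau x$ is $L^2$-orthogonal to $T_x\Fh_\tau$. On the total space of the bundle, define the 1-form
\begin{equation}\label{theta}
\Theta=\int_\Sigma\langle Ix,\nabla x\rangle .
\end{equation}
Since $\mu=0$, we have $d\Theta(u,v)=2\int_\Sigma\langle I\nabla_ux,\nabla_vx\rangle$. The tangent spaces $T_x\Fh_\tau$ are $I$-invariant and contain $x$. So $d\Theta$ is a K\"ahler form on each fibre, and the parallel paths are its characteristics. Parallel transport preserves $\Theta$ and $\|x\|$, and commutes with $\CC^*$. The level set $M_\tau=\{\|x\|=1\}$ is thus a contact manifold, which is a circle bundle over the symplectic manifold $\F_\tau$. Parallel transport gives a contactomorphism $\Upsilon:M_0\to M_1$.

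For $j=0,1$, the involution acts isometrically on $M_j$ and anticommutes with $I$. Its fixed set $\Lambda_j$ is therefore Legendrian. It double covers an embedded Lagrangian in $\F_j$, the two sheets being $x$ and $Ix$.

A path $x(\tau)\in M_\tau$ from $\Lambda_0$ to $\Lambda_1$ extends by reflection to a nowhere vanishing section of $\X$ over $X$, and so defines an equivariant line bundle $L_x$. This bundle is pulled back from $Y$ if and only if $\iota$ acts trivially on its fibres over $Z$. That happens exactly when $x(j)\in\Lambda_j^+$ for $j=0,1$, where $\Lambda_j^+$ is a certain union of components of $\Lambda_j$. If $x\in\Lambda_j^+$ then $Ix\notin\Lambda_j^+$.

\begin{defn}
A \emph{chord} is a parallel path from $\Lambda_0$ to $\Lambda_1$. For a path $B_\lambda$ of regular connections, a chord $x$ at $\lambda_*$ is \emph{transverse} if the map $(\lambda,y)\mapsto\Upsilon_\lambda(y)$, with $y\in\Lambda_0$, is transverse to $\Lambda_1$ at $(\lambda_*,x(0))$.
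\end{defn}

In all our families, $B_\lambda$ is independent of $\lambda$ near $\tau=0,1$.

\subsection{An adiabatic limit theorem}

\begin{theorem}\label{adiabatic}
Let $B_\lambda$ be a compact smooth family of regular connections.
\begin{enumerate}
\item Let $\e_n\to0$ and $\lambda_n\to\lambda$, and let $w_n$ be a Fueter section for $(h_{\e_n},B_{\lambda_n})$. Then $w_n$ is smooth and nowhere zero for large $n$. After multiplication by constants, a subsequence converges uniformly to a chord of $B_\lambda$.
\item Let $x_*$ be a transverse chord at $\lambda_*$ of a path $B_\lambda$. For small $\e$ there is a transverse crossing $(\lambda_\e,w_\e)$ for $h_\e$, converging to $(\lambda_*,x_*)$. Any sequence as in (1) with this limit eventually consists of multiples of these crossings. They depend continuously on any further compact parameters.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1.} \emph{Local convergence.} Let $w=w_n$, and let $\rho(t)$ be its $L^2$ norm on $[t-1,t+1]\times\Sigma$. Normalise so that $\max\rho=1$. Multiplying \eqref{energy} by a cut-off function in $t$ bounds $\nabla w$ in $L^2$ on every such segment. Let $\Xi'$ be the sum of the two terms of $\Xi$ in which $e^j$ is tangent to the fibre. The second fundamental form of the fibres and the mixed curvature of $B$ are $O(\e)$. So the argument for \eqref{energy} gives
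$$d(w^*\Xi')=\big(-2\langle I\nabla_tw,\fD_\tau w\rangle+O(\e)|w|(|w|+|\nabla w|)\big)\mathrm{vol}.$$
On a Fueter section the first term is $2|\nabla_tw|^2$, and the restriction of $w^*\Xi'$ to a fibre is bounded by $|w||\nabla_tw|$. Multiply by the square of a cut-off function of width $T=\e^{-1/2}$ and integrate. On every unit segment we get
$$\int|\nabla_tw|^2=\int|\fD_\tau w|^2\leq C(T^{-1}+\e T)=2C\e^{1/2}.$$
Hence any sequence of translates of the $w_n$ subconverges in $L^2_{loc}$ to a $t$-independent section with $\delbar\phi=0$. If the translates are centred at points where $\rho\geq\frac12$, the limit lies in some $\Fh_\tau$ and is nowhere zero. The convergence is then smooth by Lemma \ref{regularity}.

\smallskip\noindent\textbf{Step 2.} \emph{Normal coordinates.} Wherever $\rho\geq\frac12$, we can now write $w(t)=\exp_{x(t)}\xi(t)$. Here $x(t)\in\Fh_{\e t}$, the field $\xi(t)$ is $L^2$-orthogonal to $T_{x(t)}\Fh_{\e t}$, and $\xi\to0$ in $C^1$. Trivialise the bundle $\Fh$ along the $\tau$-line by parallel transport. The Fueter equation is $\nabla_tw=I\fD_\tau w$. Its right hand side vanishes on $\Fh_\tau$. Its linearisation $\mathcal{L}_x$ there is self-adjoint and elliptic, with kernel $T_x\Fh_\tau$. Taylor expansion turns the equation into
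\begin{equation}\label{system}
\del_tx=f_1(x,\xi),\qquad \nabla_t\xi-\mathcal L_x\xi=\e f_0(x)+f_2(x,\xi).
\end{equation}
The term $f_0$ is smooth, and for a fixed $p>3$ we have
\begin{equation}\label{errors}
|f_1|+\|f_2\|_{L^p(\Sigma)}\leq C(\e+\|\xi\|_{C^0})\|\xi\|_{W^{1,p}(\Sigma)}.
\end{equation}
The corresponding bounds hold for derivatives in $x$, $\xi$ and $\lambda$. There is no term of order $\e$ in the first equation because the trivialisation is parallel.

On normal fields $\mathcal L_x$ is invertible, so for constant $x$ the operator $\del_t-\mathcal L_x$ is invertible from $W^{1,p}$ to $L^p$ on $\R\times\Sigma$. By freezing coefficients, $\nabla_t-\mathcal L_x$ has a uniformly bounded inverse whenever $\e$ and $\del_tx$ are small. This also holds with small exponential weights, and hence in the norms given by suprema over unit segments. We use those norms below.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of (1).} Let $\mathcal J$ be the maximal interval around a maximum of $\rho$ on which $\rho\geq\frac12$. The weighted estimate and \eqref{errors} give
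$$\|\xi\|_{W^{1,p}([t-1,t+1]\times\Sigma)}\leq C\e+o(1)\,e^{-c\operatorname{dist}(t,\del\mathcal J)} .$$
The circle has length $2/\e$, so $\int_{\mathcal J}|\del_tx|\leq C\e+o(1)$. Parallel transport preserves $\|x\|$, and hence $\rho=1-o(1)$ throughout $\mathcal J$. Therefore $\mathcal J$ is the whole circle, and $\xi=O(\e)$ and $\del_tx=O(\e^2)$ everywhere. So $x$ subconverges to a parallel path. By invariance, this is a multiple of a chord.

\smallskip\noindent\textbf{Step 4.} \emph{Proof of (2).} Measure paths $x$ by the norm $\sup|x|+\e^{-1}\|\del_tx\|_{L^p}$. For $(\lambda,x)$ near $(\lambda_*,x_*)$, the contraction mapping principle solves the second equation of \eqref{system} uniquely for small $\xi$. Both $\xi(\lambda,x)$ and its derivative are $O(\e)$, and $\xi$ is invariant when $x$ is. By \eqref{errors}, the first equation becomes $dx/d\tau=O(\e)$, where the right hand side is $O(\e)$ in $C^1$ as a function of $(\lambda,x)$. The boundary conditions are $x(0)\in\Lambda_0$ and $\Upsilon_\lambda x(1)\in\R_+\Lambda_1$. Transversality says exactly that the problem $dx/d\tau=0$ with these conditions has invertible linearisation in $(\lambda,x)$. The inverse is bounded independently of $\e$. The implicit function theorem gives existence, uniqueness and continuity. It also shows that the linearisation of the Fueter equation in $(\lambda,w)$ is injective modulo scaling, which is equivalent to the conditions of Definition \ref{crossing}.
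\end{proof}

\section{Families of nilpotent Higgs fields}\label{families}

We construct two kinds of regular connections. For the first, $\F$ is a point. For the second, it is a complex surface.

\subsection{Two families of clean bundles}

The Clifford module $W_\CC=W\otimes\CC$ has $W_\CC^+=\OO\oplus K$. Its invariant section $1$ satisfies $\mu=0$. This section corresponds to $\phi_0=\alpha_0\otimes\beta_0$, where $\alpha_0$ is the inclusion of $\OO$ and $\beta_0$ is the projection to $K$. The two summands generate the eigenbundles of right multiplication by $dt$, which are exchanged by $\iota$. On each fibre we define an affine space $\PP$ of holomorphic structures on $V^+$, and for $\E\in\PP$ a subset $\Fh^*(\E)\subset\Fh(\E)$.

\smallskip\noindent\emph{Case I.} Let $V=W_\CC\oplus V'$, where $V'$ is any equivariant Clifford module. Let $\PP$ consist of the holomorphic structures for which $\alpha_0$ and $\beta_0$ are holomorphic, and put $\Fh^*=\CC^*\phi_0$.

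\smallskip\noindent\emph{Case II.} Let $N=2m$ with $m\geq4$. Let $V=W_\CC\oplus U\oplus\iota^*U$, where $U$ is a Clifford module on $X$ of rank $2(m-1)$. Then $V^+=E_1\oplus E_2$, where $E_1=\OO\oplus U^+$ and $E_2=K\oplus(\iota^*U)^+$. As $\iota$ exchanges $V^\pm$ and reverses the orientation of the fibres, we have $\chi(E_2)=-\chi(E_1)$. Choose the fibre degree of $U$ so that
$$\chi(E_1)=2-g/2 .$$
Let $\PP$ consist of the holomorphic structures for which $E_1$ is a holomorphic subbundle $\E_1$, with quotient $\E_2$. Let $\Fh^*$ consist of those $\phi$ which factor through a map $\E_2\to\E_1\otimes K$. These come from \emph{triples}
\begin{equation}\label{triples}
(\ell,\alpha,\beta),\qquad \ell\in\Pic(\Sigma),\quad 0\neq\alpha\in H^0(\E_1\otimes\ell),\quad 0\neq\beta\in H^0(\E_2^*\otimes\ell^{-1}\otimes K).
\end{equation}
In every degree, the space of triples modulo scaling has expected dimension $g+\chi(E_1)-\chi(E_2)-2=2$.

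\smallskip
In both cases $\PP$ is modelled on $\Omega^{0,1}(\mathfrak p)$ for a holomorphic subbundle $\mathfrak p\subset\End\,\E$. At $\tau=0,1$ the involution acts antiholomorphically on $\PP$. Indeed, the defining condition is $D_\tau1=0$ in Case I. In Case II it is the vanishing of the component of $D_\tau$ between $E_1$ and $E_2\otimes\Lambda^{0,1}$, and $\iota$ exchanges these bundles.

In Case I, let $\PP'\subset\PP$ be the set where the linearised equation at $\phi_0$ has kernel $\CC\phi_0$. In Case II, let it be the set where every triple is cut out transversely and has $\alpha,\beta$ nowhere zero. Call $\E$ \emph{good} if $\E\in\PP'$ and $\Fh(\E)=\Fh^*(\E)$.

\begin{prop}\label{good}
Good bundles are clean. Goodness is an open condition on $(\tau,\E)$, and the spaces $\Fh(\E)$ form a smooth fibre bundle over the good set. For each $\tau$, the good set is dense in $\PP$ and path connected. At $\tau=0,1$, its invariant points are dense among the invariant points of $\PP$.
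\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{The set $\PP'$ is non-empty.} At a nowhere vanishing $\alpha\otimes\beta$, the linearised equation for $\dot\alpha\otimes\beta+\alpha\otimes\dot\beta$ asks that, for some $a\in\Omega^{0,1}$,
\begin{equation}\label{linearised}
\delbar\dot\alpha+a\alpha=0,\qquad\delbar\dot\beta-a\beta=0,\qquad\dot\beta\alpha+\beta\dot\alpha=0 .
\end{equation}
In Case I, symmetry gives $\chi(V'^+)=0$. So $V'^+$ has a holomorphic structure without cohomology, for example a sum of general line bundles of degree $g-1$. Take its direct sum with the extension of $K$ by $\OO$ whose class $e\in H^1(K^{-1})=H^0(K^2)^*$ is a sum of evaluations at $g$ general points. Then $e:H^0(K)\to H^1(\OO)$ is an isomorphism. A solution of \eqref{linearised} has no component in $V'^+$. Write $\dot\alpha=(f,\omega)$ and $\dot\beta=(-\omega,f')$. Then $\omega\in H^0(K)$, and adding the first two equations gives $\delbar(f+f')+2e\omega=0$. So $\omega=0$ and $f+f'$ is constant, as required.

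In Case II, vary the holomorphic structures of $\E_1$ and $\E_2$. A variation $b$ changes the equation for $\alpha$ by $b\alpha$, which is arbitrary where $\alpha\neq0$, and similarly for $\beta$. By unique continuation, the universal space of triples is cut out transversely. On it the value of $\alpha$ at any point can be varied freely: cut off a local holomorphic section, and absorb the error into $b$. The same holds for $\beta$. By the Sard--Smale theorem, for generic $\E$ all triples are transverse, and those with a zero form a set of dimension $2+1-m<0$.

\smallskip\noindent\textbf{Step 2.} \emph{On $\PP'$, the kernel of the linearisation along $\Fh^*$ is $T\Fh^*$.} In Case I this is the definition. In Case II, take a solution of \eqref{linearised}. Let $\dot\alpha_2$ be the image of $\dot\alpha$ in $\E_2\otimes\ell$, and let $\dot\beta_1$ be the restriction of $\dot\beta$ to $\E_1$. Both are holomorphic, and $\dot\beta_1\alpha+\beta\dot\alpha_2=0$. By Serre duality, such pairs form the dual of the cokernel for the triple \eqref{triples}. So they vanish.

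By the implicit function theorem, $\Fh$ coincides with $\Fh^*$ near $\Fh^*$, and this persists for nearby $(\tau,\E)$. Together with the compactness of $\F$, this proves the first two assertions.

\smallskip\noindent\textbf{Step 3.} \emph{Good bundles exist.} We use the isotropy of the nilpotent cone, as in Laumon's work \cite{Laumon}. Choose a finite-dimensional affine subspace $P\subset\PP$ through a point of $\PP'$ such that $TP\to H^1(\mathfrak p)$ is onto near that point. Suppose that no nearby point is good. In each degree, the data $(\E,\ell,[\alpha],[\beta])$ with $\E\in P$ and $\alpha\otimes\beta\in\Fh\setminus\Fh^*$ form an analytic space. By Sard's theorem, some smooth stratum of one of these spaces submerses onto $P$ at some nearby point. For $b\in TP$, differentiate $\delbar\alpha=0$ along a lift of $b$ and pair with $\beta$. Since $\beta\alpha=0$, we find $\int\operatorname{tr}(b\phi)=0$. Hence $\phi$ annihilates $\Omega^{0,1}(\mathfrak p)$, and so it annihilates $\mathfrak p$ pointwise.

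In Case II this says that $\phi\in\Fh^*$, a contradiction. In Case I it says that $\phi$ maps $\ker\beta_0$ into the span of $\alpha_0$. As $\phi$ has rank one, it has the form $\alpha_0\otimes\dot\beta$ or $\dot\alpha\otimes\beta_0$. It then solves the linearised equation at $\phi_0$, so $\phi\in\CC\phi_0$. This is again a contradiction.

\smallskip\noindent\textbf{Step 4.} Let $P\subset\PP$ be any finite-dimensional affine subspace containing a good point. By Remmert's proper mapping theorem, the good set of $P$ is obtained by successively removing finitely many proper closed analytic subsets. So it is dense and connected. If $P$ is invariant, the good invariant points are dense in its real locus. Any two points of $\PP$ lie in such a subspace.
\end{proof}

An open subset of $[0,1]\times\PP$ with non-empty connected fibres contains the graph of a path between any given points over $0$ and $1$. So we can join good invariant bundles at $\tau=0,1$ by a path of good bundles, which is constant near the ends and equal to any chosen good bundle on $J$. Take $\nabla_\tau$ to be invariant, to preserve the splittings above, and to be the Levi-Civita derivative on $W_\CC$. The result is a regular connection on $X$.

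\subsection{The surface of Higgs fields}

For the rest of this section we are in Case II. An invariant Higgs field has $\deg\ell=0$, because $\sigma_j$ reverses orientation. So only that degree matters for chords, and from now on $\F$ and $M$ denote the degree zero parts.

We use the following theorem of Fulton and Lazarsfeld \cite{FL}. Let $\mathcal A\to\mathcal B$ be a map of vector bundles on an irreducible projective variety, with $\mathcal A^*\otimes\mathcal B$ ample. Then every degeneracy locus of positive expected dimension is non-empty and connected.

\begin{lemma}\label{surface}
Fix $z\in\Sigma$. For a generic good bundle, the following hold.
\begin{enumerate}
\item $\F$ is non-empty and connected, and $\pi_1(\F)\to\pi_1(\Pic^0\Sigma)=H^1(\Sigma,\Z)$ is onto.
\item The map $\F\to\mathbb{P}^{m-1}\times\mathbb{P}^{m-1}$ given by $([\alpha(z)],[\beta(z)])$ is an embedding.
\end{enumerate}
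\end{lemma}

\begin{proof}
Let $T\to\Pic^0\Sigma$ be a connected finite cover. Let $T_1,T_2\subset T$ be the loci where a non-zero $\alpha$, respectively $\beta$, exists. For an effective divisor $\Delta$ of large degree, $T_1$ is the degeneracy locus of the bundle map
$$H^0(\E_1(\Delta)\otimes\ell)\to H^0(\E_1(\Delta)\otimes\ell|_\Delta),$$
and its expected codimension is $g/2-1$. Taking $\Delta$ reduced, the target is a sum of algebraically trivial line bundles. The dual of the source is ample. This is proved in \cite{FL} when $\E_1$ is a line bundle, and follows in general by filtering $\E_1$ by line bundles. The same description applies to $T_2$.

Thus $T_1$ is connected. For generic $\E_1$ the space of pairs $(\ell,[\alpha])$ is smooth, and it maps properly onto $T_1$ with connected fibres. So $T_1$ is irreducible, of dimension at least $g/2+1$. Applying the theorem on $T_1$ shows that $T_1\cap T_2$ is non-empty and connected. Hence so is the pullback of $\F$ to $T$. The image of $\pi_1(\F)$ therefore lies in no proper subgroup of finite index, which proves (1).

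For (2), consider two distinct points $(\ell,\alpha,\beta)$ and $(\ell',\alpha',\beta')$ of $\F$. If $\alpha$ and $\alpha'$ are everywhere proportional, we may take $(\ell,\alpha)=(\ell',\alpha')$. Then every non-zero combination of $\beta$ and $\beta'$ is nowhere zero, so $\beta(z)$ and $\beta'(z)$ are independent. The same applies with $\alpha$ and $\beta$ exchanged. In the remaining case, both pairs are independent off a finite set. Their values at $z$ can then be varied independently, as in Step 1 above. So coincidences at $z$ generically form a set of dimension $4-2(m-1)<0$.

The argument for a tangent vector $(a,\dot\alpha,\dot\beta)$ is the same. If $\dot\alpha$ is everywhere proportional to $\alpha$, a gauge transformation makes $a$ and $\dot\alpha$ zero. Then $\dot\beta$ is holomorphic, so it is independent of $\beta$ at $z$. If neither pair is everywhere proportional, the tangent directions killed at $z$ generically form a set of dimension $3-2(m-1)<0$.
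\end{proof}

\begin{lemma}\label{realpoints}
For $j=0,1$ there is a good invariant bundle with $\Lambda_j^+\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $\PP_0\subset\PP$ be the invariant affine subspace on which $\alpha_0$ and $\beta_0$ are holomorphic. By Lemma \ref{surface}, some bundle has a transverse nowhere vanishing triple of degree zero. After tensoring with $\ell$ and applying automorphisms of $E_1$ and $E_2$, this triple becomes $(\OO,\alpha_0,\beta_0)$. So $(\OO,\alpha_0,\beta_0)$ is transverse at some point of $\PP_0$. By analyticity, it is transverse at some invariant point. There $\phi_0$ is represented by the invariant section $1$. By the equivariant implicit function theorem it persists, as an invariant solution, at nearby good invariant bundles. The action of $\iota$ on its line bundle over $Z$ remains trivial by continuity.
\end{proof}

\subsection{Realising Hamiltonian flows}

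A function $\mathcal H$ on $\F$ extends to a function on $\Fh$ which is invariant under the circle and homogeneous of degree two in $x$. The Hamiltonian flow of this extension preserves $M$ and $\Theta$, and lifts the flow of $\mathcal H$ on $\F$. The next result says that the auxiliary connection can imitate any such flow.

\begin{prop}\label{control}
Let $B$ be regular and independent of $\tau$ on an interval $J'\subset J$, where it is given by a bundle as in Lemma \ref{surface}. Let $\mathcal H_1,\dots,\mathcal H_l\in C^\infty(\F)$, and let $P\subset\R^l$ be a compact convex set containing $0$. There is a family $B_y$, $y\in P$, of regular connections equal to $B$ outside $J'$, with the following properties.
\begin{enumerate}
\item Parallel transport across $J'$ is as close as we wish, in $C^\infty(P\times M)$, to the time-one flow of $\sum y_i\mathcal H_i$.
\item $B$ is joined to $B_0$ by regular connections whose transports across $J'$ are as close as we wish to the identity.
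\end{enumerate}
\end{prop}

\begin{proof}
For positive endomorphisms $G_1,G_2$ of the fibres of $E_1,E_2$ at $z$, put $G=G_1\oplus G_2$. Then
$$\frac{|G\phi(z)G^{-1}|}{|\phi(z)|}=\frac{|G_1\alpha(z)|}{|\alpha(z)|}\cdot\frac{|\beta(z)G_2^{-1}|}{|\beta(z)|}.$$
The closed span of these functions in $C^\infty(\mathbb P^{m-1}\times\mathbb P^{m-1})$ contains their derivatives with respect to $G_1^2$ and $G_2^{-2}$ at the identity. These give all polynomials in the entries of the projections onto $\alpha(z)$ and $\beta(z)$, so the span is dense. By Lemma \ref{surface}(2), there are finitely many $G^{(k)}$ and constants $c_{ik}$ such that $\sum_kc_{ik}|G^{(k)}\phi(z)(G^{(k)})^{-1}|$ approximates $\mathcal H_i$ in $C^\infty(M)$.

Choose small disjoint discs $D_k$ close to $z$. Let $\zeta$ be a Hermitian endomorphism which is a cut-off function times $\log G^{(k)}$ on $D_k$, and is zero elsewhere. Let $\varpi_k$ be a function of integral one, supported where $\zeta=\log G^{(k)}$. Apply to $\E$ the complex gauge transformations $G(\tau)=\exp(\chi(\tau)\zeta)$, where $\chi$ is a bump function on $J'$. This preserves goodness. Let $\psi(\tau)$ have integral one and be supported where $\chi=1$. Define $B_y$ by also adding to $\nabla_\tau$ the term
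$$\pm i\,\psi(\tau)\sum_{i,k}y_ic_{ik}\varpi_k\,\pi_{E_1}.$$

Pull back the form \eqref{theta} to $J'\times\Fh(\E)$ by $\phi\mapsto G\phi G^{-1}$. Its integrand involves no derivatives along $\Sigma$. So the gauge transformation changes $\Theta$, in every $C^k$ norm on compact sets, by at most a constant times the area of the discs. For the right choice of sign, the added term contributes
$$\psi(\tau)\,d\tau\sum_{i,k}y_ic_{ik}\int_\Sigma\varpi_k|G\phi G^{-1}| .$$
As the discs shrink to $z$, the new form becomes as close as we wish to $\Theta+\psi(\tau)\sum y_i\mathcal H_i\,d\tau$. The characteristics of the latter give the required flow, which proves (1). For (2), replace $\zeta$ by $s\zeta$ with $s\in[0,1]$.
\end{proof}

\section{Counting multi-monopoles}\label{counting}

We can now prove the main theorems. If a regular connection $B$ has no chords, then by Theorem \ref{adiabatic} the pair $(h_\e,B)$ has no Fueter sections for small $\e$. So $\SW_X(L,h_\e,B)$ is independent of small $\e$, and we denote it by $\SW_X(L,B)$. By Proposition \ref{smoothing}, it suffices to realise the required values as these numbers, for a module $V$ whose smoothing is $S\otimes E$. Recall that a Hermitian bundle on $Y$ is determined by its rank and first Chern class.

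\subsection{A single \texorpdfstring{spin$^c$}{spinc} structure}

\begin{proof}[Proof of Theorem \ref{single}]
Take $\s_0=\s$. The hypothesis gives $E\simeq S^*\oplus E'$, so $S\otimes E\simeq W_\CC\oplus(S\otimes E')$. Hence $S\otimes E$ is the smoothing of a module $V$ as in Case I. Let $B_0$ be a regular connection on $V$ as constructed in Section \ref{families}. Let $\theta:[0,1]\to[0,1]$ increase from $0$ near $\tau=0$ to $1$ near $\tau=1$. Define $B_\lambda$ by replacing $\nabla_\tau$ with $\nabla_\tau-\pi\lambda\theta'(\tau)\varrho$, where $\varrho$ is right multiplication by $dt$ on $W_\CC$ and is zero on $V'$.

Here $M$ is the circle of unit quaternions in the span of $1$ and $dt$, modulo $\pm1$. We have $\Lambda_j=\{1,dt\}$ and $\Lambda_j^+=\{1\}$, and $\Upsilon_\lambda$ is multiplication by $\exp(\pi\lambda\,dt)$. So chords occur exactly for $\lambda\in\frac12\Z$, and they are all transverse. Those whose line bundle comes from $Y$ are
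$$u_k=\exp(\pi k\theta(\tau)\,dt),\qquad\lambda=k\in\Z .$$
These are invariant sections of $W$ with $\D_{B_k}u_k=0$ for every $\e$. So they are the crossings given by Theorem \ref{adiabatic}, and their line bundles are trivial. Also $c(u_k)>0$ for all $k$. We claim that
\begin{equation}\label{signs}
\nu(u_k)=(-1)^{kg}\nu(u_0).
\end{equation}
Since $g$ is even, Proposition \ref{wallcrossing} then shows that $\SW_X(\underline{\CC},B_{k+1/4})$ is an affine function of $k$ with slope $\pm1$, while the counts for all other $L$ are constant. This proves the theorem.

The claim is an instance of the dependence of the sign on the degree of the spinor, which was discovered for $N=2$ in \cite{DW2}. Every nowhere vanishing section of $W$ has the same tangent bundle $H=W\oplus V'$. Let $\FF_\lambda=-\pi_H\D_{B_\lambda}$. By cleanness, the kernel of $\pi_HD_\tau$ on each fibre is spanned by $1$ and $dt$. The sections lying in this kernel form an invariant subspace for $\FF_\lambda$. On its orthogonal complement $\FF_\lambda$ is invertible for small $\e$, because the anticommutator of $\e I\nabla_\tau$ with $\pi_HD_\tau$ is $O(\e)$. On the subspace itself, $\FF_\lambda=-\e I(\del_\tau-\pi\lambda\theta'I)$ with real boundary values, so its eigenvalues are $\e\pi(n-\lambda)$ for $n\in\Z$. Thus $\FF_\lambda+\kappa$ has spectral flow $-k$ over $0\leq\lambda\leq k$.

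Write $\DD(\lambda,\Psi)$ for the operator $\DD_{0,\Psi}+\kappa$ defined by $B_\lambda$. Along $\DD(\lambda,0)$ only a complex linear summand varies, so the spectral flow is even. By Lemma \ref{concentration}, the spectral flow from $\DD(k,0)$ to $\DD(k,R)$ therefore has parity $(-1)^k\nu(u_0)$.

Let $\mathcal U$ be right multiplication by $u_k$ on $iW$, so that $\fa_{u_k}=\fa_1\mathcal U$. Then $\DD(k,Ru_k)$ is conjugate to $\DD(k,R)+P$ for all $R\geq0$, where $P=\mathcal U\fd\,\mathcal U^{-1}-\fd$ has order zero. By Lemma \ref{concentration}, removing $P$ produces no spectral flow when $R$ is large. At $R=0$ it produces the spectral flow between $\fd+\kappa$ and $\mathcal U\fd\,\mathcal U^{-1}+\kappa$. Since $u_k=\pm1$ near $Z$, this can be computed on the smoothing by \eqref{resolvent}. There $W_\CC$ is the spinor bundle twisted by an $\mathrm{SU}(2)$-bundle, and $\mathcal U$ is a gauge transformation of that bundle. By the index theorem \cite{APS}, the spectral flow is $\pm\deg u_k$. In a framing of $Y$, the Gauss map $dt:\Sigma\to S^2$ has degree $\pm(g-1)$, so $\deg u_k=\pm k(g-1)$. Altogether $\nu(u_k)=(-1)^{k+k(g-1)}\nu(u_0)$, which is \eqref{signs}.
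\end{proof}

\subsection{All \texorpdfstring{spin$^c$}{spinc} structures at once}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \emph{An initial chamber.} Take $V$ as in Case II, with $U$ a sum of modules of rank two. Twist one summand by the line bundle dual to a curve in the fibre $\tau=\frac12$. This changes the first Chern class of the auxiliary bundle on $Y$ by the dual of that curve. As $H_1(\Sigma)\to H_1(Y)$ is onto, we can arrange that the smoothing of $V$ is $S\otimes E$.

By Section \ref{families} there is a regular connection which has $\Lambda_0^+,\Lambda_1^+\neq\emptyset$, and which is given on $J$ by a bundle as in Lemma \ref{surface}. Use parallel transport to regard $\Lambda_0$ and $\Lambda_1$ as Legendrians in $M=M_{1/2}$, with Lagrangian projections $\overline\Lambda_0,\overline\Lambda_1\subset\F$. A small Hamiltonian flow makes the projections transverse. Adding a constant to the Hamiltonian then makes the Legendrians disjoint. By Proposition \ref{control}, applied on the first half of $J$, we obtain a regular connection $B$ with these two properties. It has no chords.

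The function $n_0(L)=\SW_X(L,B)$ has finite support. Let $L_1,\dots,L_d$ be the line bundles where it differs from $n$, and put $k_i=|n(L_i)-n_0(L_i)|$. All further changes take place on the second half of $J$.

\smallskip\noindent\textbf{Step 2.} \emph{Arcs between the Legendrians.} A path in $M$ from $\Lambda_0^+$ to $\Lambda_1^+$, completed by parallel paths, determines a line bundle on $Y$. Inserting a loop reglues this bundle along $\Sigma$, by a gauge transformation whose class is the image of the loop in $\pi_1(\Pic^0\Sigma)=H^1(\Sigma,\Z)$. The Mayer--Vietoris map $H^1(\Sigma,\Z)\to H^2(Y,\Z)$ is onto. So by Lemma \ref{surface}(1), each $L_i$ arises from some path.

As $\F$ has real dimension four, we may take the projections of these paths to be disjoint embedded arcs. We may also assume that they meet $\overline\Lambda_0\cup\overline\Lambda_1$ only at their ends, and avoid $\overline\Lambda_0\cap\overline\Lambda_1$. Adding small loops to an arc changes its holonomy by any desired amount. So we can assume that each path is the horizontal lift of its arc.

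Straighten each arc near its ends in Weinstein charts for the two Lagrangians. By the isotropic neighbourhood theorem, the arcs then have disjoint Darboux neighbourhoods
$$\{|q|<r,\ -r<p_1<1+r,\ |p_2|<r\}\subset T^*\R^2 .$$
In these charts the arc lies on the $p_1$-axis, $\overline\Lambda_1$ is the zero section, and $\overline\Lambda_0$ is the graph of $dq_1$. Over a chart, $M$ is an open set of 1-jets with values in a circle. Because the path is horizontal, $\Lambda_1^+$ and $\Lambda_0^+$ are the 1-jet graphs of the functions $0$ and $q_1$.

Let $f(q)$ be a function such that $f-q_1$ has compact support and the graph of $df$ lies in the chart. For a suitable cut-off function $\chi$, the Hamiltonian
$$\mathcal H_f=\pm\chi(p)\big(f(q)-q_1\big)$$
moves $\Lambda_0^+$ to the 1-jet graph of $f$. We take $r$ small compared with the length of the circle. The resulting chords then lie over the critical points of $f$ with value zero. Over each such point there are two chords. One has line bundle $L_i$, and the other has a line bundle which does not come from $Y$. In a path $f_\lambda$, these chords are transverse when the critical point is non-degenerate and $\del_\lambda f\neq0$ there.

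\smallskip\noindent\textbf{Step 3.} \emph{Finger moves.} First consider functions on $\R^2$ which equal $q_1$ outside a compact set. Starting from $q_1$, push $k_i$ fingers out of the region $\{f<0\}$, and then pinch them off by raising $f$ on their necks. This gives a path $f^+_\lambda$ along which zero is a regular value, except that $k_i$ non-degenerate saddles cross it upwards. Along the path $f^-_\lambda(q)=-f^+_\lambda(-q)$, which also starts at $q_1$, exactly $k_i$ saddles cross zero downwards.

The germs of paths in which a marked saddle crosses zero upwards form a connected space. This is because the indefinite quadratic forms on $\R^2$ form a connected set, and the remaining conditions on the function are convex once the point is fixed. Choose homotopies of such germs which join all the crossings of $f^+_\lambda$ and of the reversed path $f^-_\lambda$. Other critical points are allowed in these homotopies. We can take all the paths and homotopies inside a compact convex subset of a finite-dimensional affine space of functions.

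Now transplant them into the chart. Deform $q_1$, through admissible functions without critical points, to a function which equals $cq_1$ near the origin. Near the origin, replace this by $cs\,f(q/s)$. For small $c,s>0$, all the resulting functions are admissible.

\smallskip\noindent\textbf{Step 4.} \emph{Conclusion.} The Hamiltonians $\sum_i\mathcal H_{f_i}$ that occur lie in a compact subset of a finite-dimensional vector space. Apply Proposition \ref{control} to this family. We treat the charts one after another, with a choice of $f^+$ or $f^-$ in each, so only finitely many paths and homotopies are involved. If the approximation is close enough, the chords along each path are those of the model, slightly displaced and still transverse. The marked chords also persist along the homotopies. By Proposition \ref{control}(2), the count at the start is still $n_0$.

Take $\e$ small. By Theorem \ref{adiabatic}, the Fueter sections along each path are transverse crossings which correspond to the chords, and they have the same line bundles. The homotopies give continuous families of transverse crossings. So at the $i$th stage, all upward saddles have one sign and all downward saddles have the other. By Proposition \ref{wallcrossing}, one of the paths $f^\pm$ changes the count for $L_i$ by $k_i$, and the other changes it by $-k_i$. Neither changes any other count. Choosing the appropriate path at each stage, we arrive at a regular connection without chords whose count is $n$. Proposition \ref{smoothing} completes the proof.
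\end{proof}

\appendix

\section{Regularity of Fueter sections}

In this appendix we prove the local regularity statement used in Theorem \ref{adiabatic}. The proof is the usual blow-up argument of partial regularity theory, with the Caccioppoli inequality supplied by \eqref{energy}.

\begin{lemma}\label{regularity}
Let $w_n$ be Fueter sections on an open 3-manifold, for smoothly converging parameters. Suppose that $w_n\to w$ in $L^2_{loc}$, where $w$ is continuous and nowhere zero. Then on each compact set, $w_n$ is smooth and nowhere zero for large $n$, and $w_n\to w$ smoothly.
\end{lemma}

\begin{proof}
Work on a small ball $B_r$ in normal coordinates and radial gauge, so that $\X$ is a fixed cone. Let $u$ be one of the $w_n$. Let $p\in\X$, with $|p|$ in a fixed compact subset of $(0,\infty)$. Extend $\Xi$ homogeneously as before, and let $\Xi_p$ be the closed form with constant coefficients which agrees with $\Xi$ at $(0,p)$. The coefficients of the vertical part of $\Xi$ are Lipschitz in $u$, so
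$$|u^*(\Xi-\Xi_p)|\leq C(|u-p|+r|u|)|du|+Cr|u|^2 .$$
Replace $\Xi$ by $\Xi-\Xi_p$ in \eqref{energy}, and integrate against the square of a cut-off function. This gives
\begin{equation}\label{caccioppoli}
\int_{B_{r/2}}|du|^2\leq Cr^{-2}\int_{B_r}|u-p|^2+Cr^3 .
\end{equation}

Put $e(r)=r+\min_{p\in\X}r^{-3}\int_{B_r}|u-p|^2$. We claim that there are $\vartheta,e_0>0$ such that $e(\vartheta r)\leq\frac12e(r)$ whenever $e(r)\leq e_0$ and the minimising $p$ lies in the given range. If not, take counterexamples $u_k$ with $e_k=e(r_k)\to0$ and $p_k\to p$. By \eqref{caccioppoli}, the maps
$$v_k(y)=e_k^{-1/2}\big(u_k(r_ky)-p_k\big)$$
subconverge on $B_{1/2}$, weakly in $W^{1,2}$ and strongly in $L^2$, to a map $v$ with values in $T_p\X$. The Fueter equation has the form
\begin{equation}\label{quasilinear}
\textstyle\sum_ja_j(y,u)\,\del_ju=O(r|u|),
\end{equation}
where the $a_j$ are bounded, and smooth for $u\neq0$. The rescaled coefficients converge in $L^2$ to constants. So $v$ solves the Euclidean Dirac equation and is harmonic. Choose $p_k'\in\X$ with $e_k^{-1/2}(p_k'-p_k)\to v(0)$. Comparing $u_k$ with $p_k'$ gives $\limsup e(\vartheta r_k)/e_k\leq\vartheta+C\vartheta^2$, which is less than $\frac12$ for small $\vartheta$. This proves the claim.

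Since $w$ is continuous, $e(r)$ is as small as we wish for a small fixed $r$ and all large $n$, uniformly in the centre of the ball. When we iterate the claim, the minimisers move by a total of $O(e(r)^{1/2})$, so they stay in the given range. By Campanato's criterion, the $w_n$ are uniformly H\"older continuous, and hence converge uniformly to $w$. In a chart of $\X\setminus0$, equation \eqref{quasilinear} is then a first order elliptic system with H\"older coefficients. The $L^p$ and Schauder estimates give uniform bounds on all derivatives.
\end{proof}

\end{document}
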